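\documentclass{amsart}
\usepackage{amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Viscosity solutions on Alexandrov spaces]{Viscosity solutions to second order equations on Alexandrov spaces and their Gromov--Hausdorff stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove comparison, uniqueness and existence theorems for rotation invariant, fully nonlinear, degenerate elliptic and parabolic equations of second order on compact Alexandrov spaces without boundary. We also prove that the solutions depend continuously on the space under noncollapsed Gromov--Hausdorff convergence, which is new even for smooth manifolds. The level set equation of mean curvature flow is covered. As an application, every $\lambda$-concave function on the limit of a noncollapsing sequence of such spaces is a limit of $\lambda$-concave functions. This answers a question of Petrunin, and implies that convex hypersurfaces in smoothable Alexandrov spaces inherit the lower curvature bound.
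\end{abstract}

\maketitle

\section{Introduction}

The theory of viscosity solutions, begun by Crandall and Lions and extended to second order equations by Jensen, Ishii, Lions and others, owes its usefulness to two facts. Solutions obey a comparison principle, and they survive passage to the limit. The theory in $\R^n$ and its history can be found in \cite{CIL}.

Azagra, Ferrera and Sanz \cite{AFS} carried the second order theory over to Riemannian manifolds. They found that curvature enters through one inequality: if the sectional curvature is at least $-K$, then the second derivative of $d(x,y)^2$ along a pair of parallel unit vectors is at most $2Kd(x,y)^2$. From it they deduced comparison for equations that are uniformly continuous in $x$ when $K=0$, and for equations that are also uniformly continuous in the Hessian when $K>0$. Other comparison theorems on manifolds, including those for level set flows, appear in \cite{Il,AJM,PZ,HL}. The same lower curvature bound governs the Harnack inequalities of \cite{KL,JL}.

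No upper curvature bound occurs in that inequality. This suggests that the proper setting for the theory is that of Alexandrov spaces, which include convex hypersurfaces, quotients by compact groups of isometries, and all limits of manifolds with a common lower curvature bound. It also raises a question about smooth manifolds. Suppose that two closed $n$-manifolds, with curvature and volume bounded below and diameter bounded above, are Gromov--Hausdorff close. Must the solutions of a given equation on them be close? The Euclidean stability theorem gives no information, because the Christoffel symbols are not controlled and a limit space may have a dense singular set.

First order Hamilton--Jacobi equations on metric spaces are well understood \cite{AF,GS}. For the Laplacian, stability under convergence of the space is known and comes from the variational structure \cite{CC,Sh}. Viscosity methods have also been used to prove Laplacian bounds on singular spaces \cite{ZZ12,ZZ18,MS,GMS}. We know of no comparison, existence or stability theorem for fully nonlinear second order equations on Alexandrov spaces. In this paper we prove all three for equations
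$$F(x,u,Du,D^2u)=0$$
that are invariant under rotations of the tangent space. The operator may be degenerate, nonconvex, and discontinuous at $Du=0$.

\medskip

The results and their proofs go as follows. Since there are no $C^2$ functions, in Section 2 we test a subsolution against semiconcave functions, and read their derivatives almost everywhere near the contact point. On a manifold this gives the usual notion of solution.

The difficulty is to produce enough test functions. They must have a prescribed jet at one point and satisfy nearly the same upper Hessian bound on a whole neighborhood, both in the given space and in all nearby spaces. Hessians of distance functions can oscillate wildly under Gromov--Hausdorff convergence, and only Toponogov's upper bound persists. In Section 3 we show that at almost every point this bound is sharp up to an error $o(r)$ for most base points at distance less than $r$. This is exactly the precision needed to build the test functions. Combining them with Petrunin's second variation formula, we obtain a theorem on sums that is valid at all points, including the singular ones.

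Section 4 derives comparison, under continuity hypotheses that include both of those mentioned above. Section 5 contains the main theorem: \emph{if $X_k\to X$ without collapse, then the solutions on $X_k$ converge uniformly to the solution on $X$.} Existence is proved in Section 6, where the question about smooth manifolds is answered affirmatively. Section 7 treats evolution equations. It yields a level set mean curvature flow on every compact Alexandrov space without boundary, continuous with respect to the space.

Section 8 gives two applications whose statements involve no differential equation. One of the open questions at the end of \cite{Pe07} asks whether a $\lambda$-concave function on the limit of a noncollapsing sequence can be lifted to $\lambda$-concave functions on its terms. This was known for special functions built from distance functions \cite{Per1,Ka02,Ne}. We prove it for all $\lambda$-concave functions by solving a fully nonlinear equation on each term. We deduce that \emph{convex hypersurfaces in a smoothable Alexandrov space are Alexandrov spaces with the same lower curvature bound.} This is a case of the boundary conjecture, whose connection with the lifting problem is pointed out in \cite{Pe07}. It was known for hypersurfaces in Riemannian manifolds \cite{AKP}. We do not prove the boundary conjecture in general.

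Several ideas come from earlier work. Infimal convolution, perturbation of extrema and parallel transport were combined by Zhang and Zhu \cite{ZZ12,ZZ18} to study the Laplacian. Our form of Jensen's lemma is a variant of results in \cite{MS,Gi}. Test functions with almost everywhere Hessians are used in \cite{CCKS}, and quadratic expressions in distance functions go back to Perelman \cite{Per1}.

\medskip

We use the following notation. For $n\ge2$ and $K\ge0$, let $\A(n,K)$ be the class of compact $n$-dimensional Alexandrov spaces of curvature at least $-K$ without boundary. Throughout, $X\in\A(n,K)$, and ``almost everywhere'' refers to the Hausdorff measure $\HH^n$. We write $X_k\to X$ when all these spaces belong to $\A(n,K)$ and lie isometrically in a compact metric space $Z$, in which they converge in the Hausdorff distance. Uniform convergence $u_k\to u$ means that $u_k(x_k)\to u(x)$ whenever $X_k\ni x_k\to x$.

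Geodesics are shortest paths with constant speed. A point $x$ is \emph{regular} if its tangent cone $T_x$ is Euclidean. The point $\exp_xv$ is defined when $v$ is the initial velocity of a geodesic on $[0,1]$, and formulas containing it are asserted only for such $v$. A locally Lipschitz function $f$ is \emph{$\lambda$-concave} if $f(\gamma(t))-\lambda t^2/2$ is concave for every unit speed geodesic $\gamma$ in its domain. It is \emph{semiconcave} if this holds locally for some $\lambda$, and \emph{semiconvex} if $-f$ is semiconcave. We put
$$h_a=\tfrac12d(a,\cdot)^2.$$
Finally, $S(n)$ is the space of symmetric matrices, and $C$ denotes constants depending only on the dimension, $K$ and a bound for the diameter.

\section{Second order viscosity subdifferentials on Alexandrov spaces}

We say that $f$ is \emph{twice differentiable} at a regular point $x$ if
$$f(\exp_xv)=f(x)+\langle p,v\rangle+\tfrac12\langle Av,v\rangle+o(|v|^2)$$
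for some vector $p$ and symmetric operator $A$ on $T_x$. These are unique, and we write $jf(x)=(Df(x),D^2f(x))=(p,A)$. The chain rule and the first and second order conditions at an extremum hold as usual.

We shall use five known facts.

\smallskip
\noindent\textbf{(A1)} \cite{BGP,OS} Geodesics do not branch. Angles are lower semicontinuous when geodesics and spaces converge. The function $h_a$ is $(1+Kr^2)$-concave on $B(a,r)$, and if $x$ is regular and $a=\exp_xw$, then
\begin{equation}\label{top}
h_a(\exp_xv)\le h_a(x)-\langle w,v\rangle+C|v|^2 .
\end{equation}
Almost every point is regular. At a regular point $x$, almost every vector is tangent to a geodesic, and $\exp_x$ distorts distances between vectors of length at most $r$ by $o(r)$. For geodesics $\gamma:[0,1]\to X$ issuing from a fixed point, the map $\gamma(t)\mapsto\gamma(1)$ is Lipschitz for each $t\in(0,1)$, with a constant that tends to $1$ as $t\to1$.

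The last property shows that, given $a$, almost every $x$ is an interior point of a geodesic issuing from $a$. Shortening geodesics first at one end and then at the other, with Fubini's theorem at each step, we see likewise that almost every pair $(x,y)$ consists of two interior points of a single geodesic.

\smallskip
\noindent\textbf{(A2)} \cite{Per2,AB,Pe11,ZZ12} A semiconcave function $f$ is twice differentiable almost everywhere. For every Lipschitz $\eta\ge0$ with compact support in its domain,
$$-\int\langle Df,D\eta\rangle\,d\HH^n\le\int\eta\,\tr D^2f\,d\HH^n .$$

\smallskip
\noindent\textbf{(A3)} \cite{Pe11,ZZ10,GKO,AGS} Let $P_s$ be the heat semigroup, $W$ the quadratic Wasserstein distance, and $\Ent$ the entropy relative to $\HH^n$. If $\mu,\nu$ are probability measures and $\Ent\nu<\infty$, then $s\mapsto W(P_s\mu,\nu)^2$ is continuous on $[0,\infty)$, locally absolutely continuous on $(0,\infty)$, and
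$$\frac{d}{ds}\,\frac12W(P_s\mu,\nu)^2\le \Ent\nu-\Ent P_s\mu+\frac{(n-1)K}{2}W(P_s\mu,\nu)^2 .$$

\smallskip
\noindent\textbf{(A4)} (\cite[Theorem 1.1.B]{Pe98}, in the form stated in \cite[Section 2]{ZZ18}.) Let $x\ne y$ be regular interior points of a geodesic. There are a linear isometry $T:T_x\to T_y$ and a sequence $t_j\downarrow0$ such that
$$d(\exp_x t_jv,\exp_y t_jTv)^2\le(1+Kt_j^2|v|^2)\,d(x,y)^2+o(t_j^2)$$
for every $v$ for which the left side is defined. This takes the place of \cite[Proposition 3.3]{AFS}.

\smallskip
\noindent\textbf{(A5)} (\cite{BMS}, proving a conjecture of \cite{KLP}.) Let $\omega_n$ be the volume of the Euclidean unit ball, and put $\vartheta_r(a)=1-\HH^n(B(a,r))/(\omega_nr^n)$. Then $\int_X|\vartheta_r|\,d\HH^n=o(r)$ as $r\to0$.

\medskip

Jets at different points can only be compared up to rotation. For jets on two $n$-dimensional Euclidean spaces and $\delta\ge0$, we write
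$$(q,B)\preceq_\delta(p,A)$$
if some linear isometry $O$ satisfies $|Oq-p|\le\delta$ and $OBO^{-1}\le A+\delta I$. This relation is closed under limits. It is transitive if the values of $\delta$ are added, and it is reversed by a change of sign.

\begin{defn}\label{jets}
Let $u$ be upper semicontinuous near $x$, with $u(x)$ finite. The \emph{superjet} $J^+u(x)$ is the set of $(p,A)\in\R^n\times S(n)$ with the following property. For every $\delta>0$ there is a semiconcave $\varphi$, defined near $x$, such that $u-\varphi$ has a local maximum at $x$ and
$$j\varphi\preceq_\delta(p,A)\quad\text{almost everywhere near }x.$$
The set $\overline J^+u(x)$ consists of the limits of jets in $J^+u(x_k)$, where $x_k\to x$ and $u(x_k)\to u(x)$. We put $J^-u=-J^+(-u)$ and $\overline J^-u=-\overline J^+(-u)$.
\end{defn}

The point $x$ may be singular. The maximum can always be made strict by adding a small multiple of $h_x$ to $\varphi$. Superjets are invariant under rotations and under increasing $A$. So if $J^+u(x)$ contains a jet $\preceq_\delta(p,A)$, it contains $(p',A+\delta I)$ for some $p'$ with $|p'-p|\le\delta$.

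\begin{defn}
An \emph{operator} is a continuous function $F(x,r,p,A)$ on $X\times\R\times(\R^n\setminus\{0\})\times S(n)$ that is bounded on bounded sets, is nonincreasing in $A$, and satisfies $F(x,r,Op,OAO^{-1})=F(x,r,p,A)$ for all $O\in O(n)$. Let $F_*$ and $F^*$ be its lower and upper semicontinuous envelopes, which are defined also for $p=0$.

An upper semicontinuous $u$ is a \emph{subsolution} of $F=0$ if $F_*(x,u(x),p,A)\le0$ whenever $(p,A)\in J^+u(x)$. A lower semicontinuous $u$ is a \emph{supersolution} if $F^*(x,u(x),p,A)\ge0$ whenever $(p,A)\in J^-u(x)$. A \emph{solution} is both.
\end{defn}

These inequalities extend to $\overline J^\pm u(x)$ by semicontinuity.

\begin{rem}
On a Riemannian manifold we recover the solutions of \cite{AFS}. Indeed, $C^2$ functions are allowed in Definition \ref{jets}, so classical superjets belong to $J^+$. Conversely, let $\varphi$ be as in that definition. In normal coordinates at $x$ it is semiconcave, and its Euclidean jets are $\preceq_{2\delta}(p,A)$ almost everywhere near $x$. Euclidean sup-convolution and Jensen's lemma \cite[Appendix]{CIL} give classical superjets $\preceq_{3\delta}(p,A)$ at points $x_k\to x$ with $u(x_k)\to u(x)$. By \cite[Proposition 2.8]{AFS}, a rotation of $(p,A)$ is a limit of classical superjets.
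\end{rem}

The next lemma moves a maximum off any given null set. We will apply it on $X$ and on $X\times X\in\A(2n,K)$.

\begin{lem}\label{jensen}
Let $w$ be semiconvex and have a local maximum at $z$, and let $N$ be a null set. For every $\delta>0$ there are a regular point $y\in B(z,\delta)\setminus N$ and $\xi\in T_y$, with $|\xi|\le\delta$, such that
$$w(\exp_yv)\le w(y)+\langle\xi,v\rangle+\delta|v|^2\quad\text{for all small }v .$$
\end{lem}

\begin{proof}
Assume that $w\le w(z)=0$ on $B(z,\rho)$, where $\rho<\delta$ is small, and let $\eps>0$. Define
$$\psi=\min\{-w/\eps+2h_z,\ \rho^2/4\}\quad\text{on }B(z,\rho).$$
It equals $\rho^2/4$ outside $B(z,\rho/2)$, and we extend it by this constant. Then $\psi$ is semiconcave on the whole space, so (A2) gives $P_s\psi\le\psi+Ls$ for some $L$.

For $b\in B(z,\rho/2)$ put $\psi^c(b)=\min(\psi+h_b)$, and let $y(b)$ be a Borel choice of minimum point. Since $\psi^c(b)\le h_b(z)<\rho^2/4$, the truncation is inactive near $y(b)$. Let $\nu$ be the normalized volume on $B(z,\rho/2)$, and let $\mu=y_\#\nu$. We have $\psi^c(b)-\psi(y)\le\frac12d(y,b)^2$ for all $y$, with equality for $y=y(b)$. Hence
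$$\tfrac12W(P_s\mu,\nu)^2\ge\int\psi^c\,d\nu-\int P_s\psi\,d\mu\ge\int\psi^c\,d\nu-\int\psi\,d\mu-Ls\ge\tfrac12W(\mu,\nu)^2-Ls .$$
Integrating (A3) over $(0,s)$, we obtain
$$\frac1s\int_0^s\Ent P_t\mu\,dt\le\Ent\nu+L+C .$$
Entropy is lower semicontinuous, so $\Ent\mu<\infty$ and $\mu$ is absolutely continuous. Thus some $y=y(b)$ is regular and lies outside $N$. The function $w-\eps(2h_z+h_b)$ has a local maximum at $y$, and \eqref{top} gives the conclusion if $\eps$ is small.
\end{proof}

\begin{cor}\label{ae}
Let $U$ be semiconvex and $N$ a null set.
\begin{enumerate}
\item If $\varphi$ is semiconcave and $U-\varphi$ has a local maximum at $z$, there are points $z_k\to z$ outside $N$ at which both functions are twice differentiable, $|DU-D\varphi|\to0$, and $D^2U\le D^2\varphi+o(1)I$.
\item If $(q,B)\in J^+U(z)$, there are $z_k\to z$ outside $N$ with $jU(z_k)\preceq_{o(1)}(q,B)$.
\end{enumerate}
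\end{cor}

\begin{proof}
For (1), apply the lemma to $U-\varphi$, adding to $N$ the points where either function is not twice differentiable. Part (2) follows from (1) and Definition \ref{jets}.
\end{proof}

\section{Two key properties of the Hessian of the squared distance}

The first property concerns $h_a$ with $a$ fixed. By (A1) and (A2), the operator
$$E_r(a,x)=(1+Kr^2)I-D^2h_a(x)$$
is defined and nonnegative for almost every $x\in B(a,r)$. We show that it is usually of size $o(r)$.

\begin{lem}\label{sharp}
There are a sequence $r_j\downarrow0$ and a set $X_0\subset X$ of full measure, consisting of regular points, such that every $x\in X_0$ has the following properties.
\begin{enumerate}
\item For almost every $a$, the function $h_a$ is twice differentiable at $x$, and $x$ is an interior point of a geodesic issuing from $a$.
\item $\displaystyle\int_{B(x,r_j/2)}\tr E_{r_j}(a,x)\,d\HH^n(a)=o(r_j^{n+1})$.
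\end{enumerate}
\end{lem}

\begin{proof}
Property (1) holds for almost every $x$ by Fubini's theorem. For (2), fix $a$ and put $V(s)=\HH^n(B(a,s))$. The Bishop and Bishop--Gromov inequalities give
\begin{equation}\label{vol}
|V(s)-\omega_ns^n|\le C(|\vartheta_r(a)|+r^2)r^n\qquad(0<s\le r\le1).
\end{equation}
Take a smooth $\eta\ge0$ that equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$, and put $\kappa(s)=n\eta(s)+s\eta'(s)$. Apply (A2) to $h_a$ with the test function $\eta(d(a,\cdot)/r)$. This gives
\begin{align*}
\int_{B(a,r/2)}\tr E_r(a,x)\,d\HH^n(x)&\le Cr^{n+2}+\int\kappa(d(a,x)/r)\,d\HH^n(x)\\
&=Cr^{n+2}-\int_0^1\kappa'(s)V(sr)\,ds .
\end{align*}
The last integral vanishes if $V(sr)$ is replaced by $\omega_n(sr)^n$, because $\kappa(s)s^{n-1}=(s^n\eta)'$. By \eqref{vol}, the left side is therefore at most $C(|\vartheta_r(a)|+r^2)r^n$.

Now integrate in $a$, use (A5), and exchange the order of integration. We find that
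$$x\mapsto r^{-n-1}\int_{B(x,r/2)}\tr E_r(a,x)\,d\HH^n(a)$$
tends to zero in $L^1(X)$. Along some sequence $r_j$ it tends to zero almost everywhere.
\end{proof}

We call the points of $X_0$ \emph{good}. At a good point, every second order expansion is realized by test functions that can be transplanted to nearby spaces.

\begin{prop}\label{test}
Let $w$ be twice differentiable at a good point $x$, with $jw(x)=(p,A)$. Let $\delta>0$ and $X_k\to X$. There are a ball $B\subset Z$ centered at $x$, a semiconcave function $\psi$ on $B\cap X$, and, for large $k$, semiconcave functions $\psi_k$ on $B\cap X_k$, such that:
\begin{enumerate}
\item $w-\psi$ has a strict local maximum at $x$, and $\psi_k\to\psi$ uniformly;
\item $j\psi\preceq_\delta(p,A)$ and $j\psi_k\preceq_\delta(p,A)$ almost everywhere.
\end{enumerate}
\end{prop}

\begin{proof}
Let $e_1,\dots,e_{2n}$ be an orthonormal basis of $T_x$ together with its negatives. Fix a small dimensional constant $\sigma>0$, and let $r=r_j$ with $j$ large. By (A1), for each $i$ the points $a=\exp_xv$ with $|v/r+e_i/4|<\sigma$ include a ball of radius $\sigma r/2$. Its volume is at least $cr^n$, with $c>0$ independent of $j$. Lemma \ref{sharp} thus provides points $a_i\in B(x,r/2)$ that satisfy its condition (1) and for which
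$$\xi_i:=Dh_{a_i}(x)\quad\text{satisfies}\quad|\xi_i/r-e_i/4|<\sigma,\qquad \tr E_r(a_i,x)=o(r).$$
If $\sigma$ is small, the convex hull of the vectors $\xi_i/r$ contains a ball of fixed size about the origin. So we can write $p=\sum c_i\xi_i$ with $0<c_i\le C(1+|p|)/r$. We now fix $j$ so large that
\begin{equation}\label{small}
\sum_ic_iE_r(a_i,x)\le\tfrac\delta3I .
\end{equation}

Since the $\xi_i$ span $T_x$, there is a symmetric matrix $(q_{il})$ such that
\begin{equation}\label{qil}
\sum_{i,l}q_{il}\,\xi_i\otimes\xi_l=A+\tfrac\delta3I-\sum_ic_iD^2h_{a_i}(x).
\end{equation}
Put $g_i=h_{a_i}-h_{a_i}(x)$ and
$$\psi=\sum_ic_ig_i+\frac12\sum_{i,l}q_{il}g_ig_l .$$
Then $j\psi(x)=(p,A+\frac\delta3I)$, so $w-\psi$ has a strict local maximum at $x$. Choose $a_i^k\in X_k$ converging to $a_i$, and define $\psi_k$ by the same formula, with $g_i^k=h_{a_i^k}-h_{a_i}(x)$ in place of $g_i$. This proves (1). For (2) it is enough to treat $\psi_k$, since the constant sequence $X_k=X$ is allowed.

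If $B$ is small and $k$ is large, the coefficients $c_i'=c_i+\sum_lq_{il}g_l^k$ are positive on $B\cap X_k$. Thus $\psi_k$ is a smooth increasing function of semiconcave functions, and is itself semiconcave. At almost every $y\in B\cap X_k$, writing $\xi_i'=Dh_{a_i^k}(y)$, we have
\begin{equation}\label{upper}
D\psi_k=\sum_ic_i'\xi_i',\qquad D^2\psi_k\le(1+Kr^2)\sum_ic_i'\,I+\sum_{i,l}q_{il}\,\xi_i'\otimes\xi_l' .
\end{equation}

We claim that $\langle\xi_i',\xi_l'\rangle\to\langle\xi_i,\xi_l\rangle$ as $k\to\infty$ and $y\to x$. The lengths converge, so only the angles matter. Let $b_i$ lie beyond $x$ on a geodesic from $a_i$ through $x$, and take $b_i^k\to b_i$. The geodesics from $x$ to $a_i$ and to $b_i$ are unique, because geodesics do not branch. They are therefore the limits of the geodesics from $y$ to $a_i^k$ and to $b_i^k$. Lower semicontinuity of angles gives $\liminf\angle a_i^kya_l^k\ge\angle a_ixa_l$. It also gives
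\begin{align*}
\limsup\angle a_i^kya_l^k&\le\limsup\,(2\pi-\angle a_i^kyb_i^k-\angle b_i^kya_l^k)\\
&\le\pi-\angle b_ixa_l=\angle a_ixa_l .
\end{align*}
This proves the claim.

Both $T_y$ and $T_x$ have dimension $n$. By the claim they can be identified isometrically in such a way that $\xi_i'\to\xi_i$ for all $i$. Also $c_i'\to c_i$. By \eqref{qil}, the right sides in \eqref{upper} then converge to
$$p\qquad\text{and}\qquad A+\tfrac\delta3I+\sum_ic_iE_r(a_i,x).$$
In view of \eqref{small}, assertion (2) holds when $B$ is small and $k$ is large.
\end{proof}

The second property concerns the distance as a function of both variables. We use its fourth power, which will allow singular operators.

\begin{lem}\label{double}
Let $U$ be semiconvex near $x$ and $V$ semiconcave near $y$. Suppose that $U(x')-V(y')-\frac\alpha4d(x',y')^4$ has a local maximum at $(x,y)$, where $\alpha>0$. Given a null set $N$, there are $x_k\to x$ and $y_k\to y$ outside $N$ such that
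$$jU(x_k)\preceq_{o(1)}\bigl(DV(y_k),\ D^2V(y_k)+K\alpha\,d(x,y)^4I\bigr).$$
\end{lem}

\begin{proof}
The function $d^2$ is twice the squared distance to the diagonal of $X\times X$. Hence $d^2$ and $d^4$ are semiconcave, and the function in the statement is semiconvex. Apply Lemma \ref{jensen} to it on $X\times X$. We obtain a pair $(x',y')$ and a vector $(\xi_1,\xi_2)$. By (A1) and (A2) we can require that $x',y'\notin N$ be distinct interior points of one geodesic, at which $U$ and $V$ respectively are twice differentiable.

Let $T$ and $t_j$ be given by (A4). For almost every $v\in T_{x'}$, both $v$ and $Tv$ are tangent to geodesics. Evaluating the inequality of Lemma \ref{jensen} at $t_j(v,Tv)$, we get
\begin{multline*}
t_j\langle DU-\xi_1-T^{-1}(DV+\xi_2),v\rangle+\tfrac12t_j^2\langle(D^2U-T^{-1}D^2V\,T)v,v\rangle\\
\le t_j^2\bigl(\tfrac12K\alpha\,d(x',y')^4+2\delta\bigr)|v|^2+o(t_j^2).
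\end{multline*}
The linear form in the first term is nonpositive almost everywhere, so it vanishes. Hence $|DU-T^{-1}DV|\le2\delta$ and
$$D^2U\le T^{-1}D^2V\,T+(K\alpha\,d(x',y')^4+4\delta)I.$$
Now let $\delta\to0$.
\end{proof}

For an upper semicontinuous $u:X\to[-\infty,\infty)$, not identically $-\infty$, define
$$u^\alpha(z)=\max_{x\in X}\Bigl(u(x)-\frac\alpha4d(x,z)^4\Bigr).$$
This function is semiconvex and $C\alpha$-Lipschitz. A point where the maximum is attained will be called a \emph{foot} of $z$. If $z_k\to z$ and feet $x_k$ of $z_k$ converge to $x$, then $x$ is a foot of $z$ and $u(x_k)\to u(x)$. Feet may well be singular points.

\begin{prop}\label{magic}
Let $u^\alpha$ be twice differentiable at a good point $z$, with $ju^\alpha(z)=(p,A)$. Let $x$ be a foot of $z$, and put $\ell=d(x,z)$. Then
$$(p,A+K\alpha\ell^4I)\in J^+u(x),\qquad|p|=\alpha\ell^3,\qquad A\ge-C\alpha\ell^2I .$$
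\end{prop}

\begin{proof}
The function $u(x)-\alpha h_x^2$ touches $u^\alpha$ from below at $z$. Together with \eqref{top}, this gives the last two assertions.

Let $\delta>0$. Proposition \ref{test} gives a semiconcave $V$ on a neighborhood of a closed ball $\overline B(z,\rho)$, with $jV\preceq_\delta(p,A)$ almost everywhere. We can arrange that $V\ge u^\alpha$, with equality only at $z$. Put
$$\varphi(x')=\min_{z'\in\overline B(z,\rho)}\Bigl(V(z')+\frac\alpha4d(x',z')^4\Bigr).$$
Then $\varphi$ is semiconcave, $\varphi\ge u$, and $\varphi(x)=u(x)$. For $x'=x$ the only minimizer is $z$. Hence for $x'$ near $x$ all minimizers are near $z$.

Let $x'$ be a good point near $x$ at which $\varphi$ is twice differentiable, and let $z'$ be a minimizer. Let $\eta>0$. Proposition \ref{test}, applied to $-\varphi$, gives a semiconvex $U$ such that $U-\varphi$ has a local maximum at $x'$ and $j\varphi(x')\preceq_\eta jU$ almost everywhere. The function $U-V-\frac\alpha4d^4$ of two variables then has a local maximum at $(x',z')$. By Lemma \ref{double}, and letting $\eta\to0$,
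$$j\varphi(x')\preceq_\delta\bigl(p,A+K\alpha\,d(x',z')^4I\bigr).$$
Thus $j\varphi\preceq_{2\delta}(p,A+K\alpha\ell^4I)$ almost everywhere near $x$, as required.
\end{proof}

We can now prove the theorem on sums.

\begin{thm}\label{sums}
Let $u$ be upper semicontinuous near $x$, and let $v$ be lower semicontinuous near $y$. Suppose that $u(x')-v(y')-\frac\alpha4d(x',y')^4$ has a finite local maximum at $(x,y)$, and put $\ell=d(x,y)$. Then there is $(p,A)$, with $|p|=\alpha\ell^3$ and $\|A\|\le C\alpha\ell^2$, such that
$$(p,A+\sigma I)\in\overline J^+u(x),\qquad(p,A-\sigma I)\in\overline J^-v(y),\qquad\sigma=\tfrac12K\ell|p| .$$
\end{thm}

\begin{proof}
Set $u=-\infty$ and $v=+\infty$ outside small closed balls about $x$ and $y$, so that the maximum $M$ is global. Let $U=u^{8\alpha}$ and $V=-(-v)^{8\alpha}$. For any three points,
$$d(x',y')^4\le8d(x',z)^4+8d(z,y')^4,$$
with equality exactly when $z$ is a midpoint of $x'$ and $y'$. Hence $U-V\le M$, with equality at a midpoint $z$ of $x$ and $y$.

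If $x'$ is any foot of $z$ for $U$, the case of equality shows that $z$ is a midpoint of $x'$ and $y$. As geodesics do not branch, $x'=x$. Likewise $y$ is the only foot of $z$ for $V$.

By Corollary \ref{ae} there are good points $z_k\to z$ at which $jU=(p_k,A_k)$ and $jV=(q_k,B_k)$ satisfy $|p_k-q_k|\to0$ and $A_k\le B_k+o(1)I$. Their feet converge to $x$ and $y$, together with the values of $u$ and $v$. Apply Proposition \ref{magic} to $u$ and to $-v$, with $8\alpha$ in place of $\alpha$. It shows that $|p_k|\to\alpha\ell^3$, and that along a subsequence, in orthonormal frames,
$$p_k\to p,\quad A_k\to A,\quad B_k\to B,\qquad-C\alpha\ell^2I\le A\le B\le C\alpha\ell^2I .$$
It also gives $(p,A+\sigma I)\in\overline J^+u(x)$ and $(p,B-\sigma I)\in\overline J^-v(y)$, where $\sigma=8K\alpha(\ell/2)^4=\frac12K\ell|p|$. In the second inclusion $B$ may be lowered to $A$.
\end{proof}

\section{Comparison results}

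We consider the following conditions on an operator $F$.
\begin{enumerate}
\item[(H1)] There is $\gamma>0$ such that $F(x,r,p,A)-F(x,s,p,A)\ge\gamma(r-s)$ for $r\ge s$.
\item[(H2)] For each $R$ there is a function $\omega$, with $\omega(0+)=0$, such that
$$F(y,r,p,A-\sigma I)-F(x,r,p,A+\sigma I)\le\omega\bigl(d(x,y)(1+|p|)\bigr)$$
whenever $x\ne y$, $|r|\le R$ and $\sigma=\frac12Kd(x,y)|p|$.
\item[(H3)] $F_*(x,r,0,0)=F^*(x,r,0,0)$.
\end{enumerate}
Condition (H3) is automatic if $F$ extends continuously to $p=0$. When $K=0$, condition (H2) follows from uniform continuity in $x$, the hypothesis of \cite[Corollary 4.8]{AFS}. When $K>0$, it follows from uniform continuity in $(x,A)$, the hypothesis of \cite[Corollary 4.10]{AFS}.

\begin{thm}\label{comparison}
Let $F$ satisfy {\rm(H1)--(H3)}, and let $\Omega\subset X$ be open, possibly equal to $X$. Let $u,-v:\overline\Omega\to\R$ be upper semicontinuous. If $u$ is a subsolution and $v$ a supersolution of $F=0$ in $\Omega$, and $u\le v$ on $\partial\Omega$, then $u\le v$ in $\Omega$.
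\end{thm}

\begin{proof}
Suppose that $m=\max(u-v)>0$. Let $(x_\alpha,y_\alpha)$ maximize $u(x)-v(y)-\frac\alpha4d(x,y)^4$ on $\overline\Omega\times\overline\Omega$, and put $\ell=d(x_\alpha,y_\alpha)$. Then $u(x_\alpha)-v(y_\alpha)\ge m$, and both values stay bounded. By the usual compactness argument \cite[Proposition 3.7]{CIL}, $\alpha\ell^4\to0$ as $\alpha\to\infty$, and both points lie in $\Omega$ for large $\alpha$. Theorem \ref{sums} gives
$$F_*(x_\alpha,u(x_\alpha),p,A+\sigma I)\le0\le F^*(y_\alpha,v(y_\alpha),p,A-\sigma I).$$
If $\ell=0$, then $p$, $A$ and $\sigma$ vanish, and (H1) and (H3) give $\gamma m\le0$. If $\ell>0$, then $p\ne0$, and (H1) and (H2) give $\gamma m\le\omega(\ell+\alpha\ell^4)$. Both are impossible for large $\alpha$.
\end{proof}

\section{Stability under Gromov--Hausdorff convergence}

Let $X_k\to X$, and let $u_k$ be functions on $X_k$. Their upper relaxed limit is the upper semicontinuous function
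$$u(x)=\sup\bigl\{\limsup_ku_k(x_k):\ X_k\ni x_k\to x\bigr\}.$$
The lower relaxed limit is defined symmetrically. The following proposition extends \cite[Proposition 6.1]{AFS} to varying spaces. The function $\varphi$ in it need not have any good lift to $X_k$, so we first move the contact to a good point.

\begin{prop}\label{stab}
Let $u_k:X_k\to[-\infty,\infty)$ be upper semicontinuous and uniformly bounded above, with upper relaxed limit $u$. Suppose that $\varphi$ is semiconcave, that $u-\varphi$ has a finite local maximum at $x$, and that $j\varphi\preceq_\delta(p,A)$ almost everywhere near $x$, where $\delta>0$. Then, along a subsequence, there are $x_k\in X_k$ and $p_k$ such that
$$x_k\to x,\quad u_k(x_k)\to u(x),\quad|p_k-p|\le2\delta,\quad(p_k,A+2\delta I)\in J^+u_k(x_k).$$
\end{prop}

\begin{proof}
Fix $0<\eta\le\delta/5$. By a diagonal argument, it suffices to find, for infinitely many $k$, a point $x_k$ and a jet in $J^+u_k(x_k)$ that is $\preceq_{\delta+5\eta}(p,A)$, with $d(x_k,x)<\eta$ and $|u_k(x_k)-u(x)|<\eta$.

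Perturb $\varphi$ so that the maximum is strict on a closed ball about $x$, and $j\varphi\preceq_{\delta+\eta}(p,A)$ almost everywhere on that ball. Let $z_\alpha$ maximize $u^\alpha-\varphi$ on the ball. Every foot $x'$ of $z_\alpha$ satisfies
$$u(x')-\tfrac\alpha4d(x',z_\alpha)^4-\varphi(z_\alpha)\ge u(x)-\varphi(x).$$
By strictness and upper semicontinuity, as $\alpha\to\infty$ we get $z_\alpha\to x$, $x'\to x$, $u(x')\to u(x)$ and $\alpha\,d(x',z_\alpha)^4\to0$, for any choice of feet. Fix $\alpha$ so large that $z_\alpha$ is interior to the ball and, for $z=z_\alpha$, all feet $x'$ of $z$ satisfy
\begin{equation}\label{feet}
d(x',x)<\eta,\qquad|u(x')-u(x)|<\eta,\qquad K\alpha\,d(x',z)^4<\eta .
\end{equation}
The same is then true for all $z$ near $z_\alpha$. By Corollary \ref{ae}, we can choose such a $z$ that is good and for which
$$(q,B):=ju^\alpha(z)\preceq_{\delta+2\eta}(p,A).$$

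Apply Proposition \ref{test} to $u^\alpha$ at $z$, with tolerance $\eta$, and let $\psi$ and $\psi_k$ be the resulting functions. Directly from the definitions, $u^\alpha$ is the upper relaxed limit of the equi-Lipschitz functions $u_k^\alpha$. Since the maximum of $u^\alpha-\psi$ at $z$ is strict, along a subsequence $u_k^\alpha-\psi_k$ has local maxima at points converging to $z$, at which $u_k^\alpha$ tends to $u^\alpha(z)$. Corollary \ref{ae}, applied in $X_k$, now gives good points $z_k\in X_k$ such that
$$z_k\to z,\qquad u_k^\alpha(z_k)\to u^\alpha(z),\qquad ju_k^\alpha(z_k)\preceq_{2\eta}(q,B).$$

Let $x_k$ be a foot of $z_k$ for $u_k^\alpha$. Along a further subsequence $x_k\to x'$, and
$$u(x')\ge\lim u_k(x_k)=u^\alpha(z)+\tfrac\alpha4d(x',z)^4\ge u(x').$$
So $x'$ is a foot of $z$ and $u_k(x_k)\to u(x')$. By \eqref{feet} and Proposition \ref{magic} in $X_k$, the points $x_k$ have the required properties for large $k$.
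\end{proof}

The proposition is local, since we may set $u_k=-\infty$ outside a closed ball of $Z$. We say that operators $F_k$ on $X_k$ \emph{converge} to an operator $F$ on $X$ if
$$F_*(x,r,p,A)\le\liminf F_k(x_k,r_k,p_k,A_k)\le\limsup F_k(x_k,r_k,p_k,A_k)\le F^*(x,r,p,A)$$
whenever the arguments converge and $p_k\ne0$. The same inequalities then hold for the envelopes of $F_k$. For example, $r+G(p,A)-f_k(x)$ converges to $r+G(p,A)-f(x)$ if $f_k\to f$ uniformly.

\begin{thm}\label{main}
Let $X_k\to X$ in $\A(n,K)$, and let $F_k$ converge to $F$.
\begin{enumerate}
\item The upper relaxed limit of uniformly bounded subsolutions of $F_k=0$ is a subsolution of $F=0$. The symmetric statement holds for supersolutions.
\item If $F$ satisfies {\rm(H1)--(H3)} and $u_k$ are uniformly bounded solutions of $F_k=0$ on $X_k$, then $u_k$ converges uniformly to the unique solution of $F=0$ on $X$.
\end{enumerate}
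\end{thm}

\begin{proof}
Let $u$ be the upper relaxed limit, and let $(p,A)\in J^+u(x)$. For every $\delta>0$, Proposition \ref{stab} gives $F_*(x,u(x),p_\delta,A+2\delta I)\le0$ for some $p_\delta$ with $|p_\delta-p|\le2\delta$. Letting $\delta\to0$ proves (1).

In (2), part (1) and Theorem \ref{comparison} show that the upper relaxed limit does not exceed the lower one. So they coincide, which means uniform convergence to a solution.
\end{proof}

\section{Existence results}

\begin{thm}\label{perron}
Let $F$ satisfy {\rm(H1)--(H3)}. Then $F=0$ has a unique solution on $X$. If $\Omega\subset X$ is open, and there are a subsolution $\underline u$ and a supersolution $\overline u$ in $C(\overline\Omega)$ that agree on $\partial\Omega$, then there is a unique solution in $C(\overline\Omega)$ with these boundary values.
\end{thm}

\begin{proof}
By Corollary \ref{ae}(2), every superjet $(q,B)$ of a constant has $q=0$ and $B\ge0$, and symmetrically for subjets. By (H1), large negative and positive constants can therefore serve as $\underline u$ and $\overline u$ when $\Omega=X$. So it suffices to prove the second statement.

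We follow Perron's method. Let $w$ be the supremum of all subsolutions between $\underline u$ and $\overline u$. Given $x\in\Omega$, choose such subsolutions $w_k$ and points $x_k\to x$ with $w_k(x_k)\to w^*(x)$. The upper relaxed limit of $w_k$ is a subsolution by Theorem \ref{main}(1), applied locally with $X_k=X$. It touches $w^*$ from below at $x$. Hence $w^*$ is a subsolution, and $w=w^*$.

Suppose that $w_*$ is not a supersolution. Then $F^*(x,w_*(x),p,A)<0$ for some $x\in\Omega$ and $(p,A)\in J^-w_*(x)$. For some $\delta>0$ we have $F^*(x',r,q,B)<0$ whenever $(x',r)$ is near $(x,w_*(x))$ and $(p,A)\preceq_\delta(q,B)$. Choose a semiconvex $\varphi$ that touches $w_*$ strictly from below at $x$, with $(p,A)\preceq_\delta j\varphi$ almost everywhere near $x$.

By Corollary \ref{ae}(2), $\varphi+\eps$ is a subsolution in a small ball about $x$ for all small $\eps>0$. If $\eps$ is small enough, it lies below $w$ near the boundary of that ball. Replacing $w$ by $\max\{w,\varphi+\eps\}$ in the ball gives a subsolution that exceeds $w$ somewhere. It lies below $\overline u$ by comparison, and this contradicts the definition of $w$.

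Thus $w_*$ is a supersolution. Theorem \ref{comparison} gives $w=w_*$, and also uniqueness.
\end{proof}

Call an operator $G(p,A)$ \emph{admissible} if $G_*(0,0)=G^*(0,0)$ and, in case $K>0$, $G$ is uniformly continuous in $A$, uniformly with respect to $p$. Then $r+G(p,A)-f(x)$ satisfies (H1)--(H3) for every continuous $f$. We can now answer the question in the introduction.

\begin{cor}
Fix $n,K,D,v,\eps>0$, an admissible $G$, and a modulus of continuity. There is $\delta>0$ with the following property. Let $X,Y\in\A(n,K)$ have diameter at most $D$ and volume at least $v$, and lie at Hausdorff distance less than $\delta$ in some metric space. Let $f:X\cup Y\to[-1,1]$ have the given modulus of continuity. Then the solutions $u_X$ and $u_Y$ of
$$u+G(Du,D^2u)=f$$
on $X$ and $Y$ satisfy $|u_X(x)-u_Y(y)|<\eps$ whenever $d(x,y)<\delta$.
\end{cor}

\begin{proof}
Otherwise there are counterexamples $X_k,Y_k,f_k$ with $\delta\to0$. By the compactness theorems of Gromov and Arzel\`a--Ascoli, we may assume that $X_k$ and $Y_k$ converge to the same space, and that $f_k$ converges uniformly. The limit has dimension $n$ by the volume bound, and has no boundary by Perelman's stability theorem \cite{Ka07}. The solutions are uniformly bounded, by comparison with constants. By Theorem \ref{main} both sequences of solutions have the same uniform limit, a contradiction.
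\end{proof}

\section{Evolution equations}

Let $G$ be admissible. We consider
\begin{equation}\label{par}
u_t+G(Du,D^2u)=0\quad\text{on }X\times(0,\infty).
\end{equation}
We write $(\tau,p,A)\in\mathcal P^+u(x,t)$ if for every $\delta>0$ there are a semiconcave $\varphi$ and a $C^1$ function $g$ such that $g'(t)=\tau$, the function $u(x',t')-\varphi(x')-g(t')$ has a local maximum at $(x,t)$, and $j\varphi\preceq_\delta(p,A)$ almost everywhere near $x$. A subsolution is an upper semicontinuous function for which $\tau+G_*(p,A)\le0$ on these sets. Supersolutions are defined symmetrically.

The following immediate observation reduces matters to the elliptic case. Let $g$ be $C^1$ on a compact interval $\mathcal I$, and put $\hat u=\max_{t\in\mathcal I}(u(\cdot,t)-g(t))$. If the maximum defining $\hat u(x)$ is attained at an interior time $t$, then
\begin{equation}\label{reduce}
(p,A)\in J^+\hat u(x)\quad\Longrightarrow\quad(g'(t),p,A)\in\mathcal P^+u(x,t).
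\end{equation}

\begin{thm}\label{parabolic}
Let $G$ be admissible.
\begin{enumerate}
\item If $u$ is a subsolution and $v$ a supersolution of \eqref{par}, semicontinuous up to $t=0$, and $u\le v$ at $t=0$, then $u\le v$.
\item For every $f\in C(X)$ there is a unique continuous solution $S_tf$ with initial value $f$.
\item If $X_k\to X$ and $f_k\to f$ uniformly, with $f_k\in C(X_k)$, then $S_tf_k\to S_tf$ uniformly on bounded time intervals.
\item Suppose that $G(\mu p,\mu A+\beta p\otimes p)=\mu G(p,A)$ for all $\mu>0$ and $\beta\in\R$. Then $S_t(\theta\circ f)=\theta\circ S_tf$ for every continuous nondecreasing $\theta:\R\to\R$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) If this fails, then $u-\eps/(T-t)-v$ is positive somewhere on $X\times[0,T)$, for suitable $T,\eps>0$. Rename $u-\eps/(T-t)$ as $u$. Maximize
$$u(x,t)-v(y,s)-\tfrac\alpha4d(x,y)^4-\tfrac\alpha2(t-s)^2$$
over $x,y\in X$ and $t,s\in[0,T]$, at a point $(\bar x,\bar y,\bar t,\bar s)$. As $\alpha\to\infty$ we have $\alpha\,d(\bar x,\bar y)^4\to0$, and eventually $\bar t,\bar s\in(0,T)$. Put $\tau=\alpha(\bar t-\bar s)$ and
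$$g_1(t)=\tau(t-\bar t)+2\alpha(t-\bar t)^2,\qquad g_2(s)=\tau(s-\bar s)-2\alpha(s-\bar s)^2 .$$
Then
$$\tfrac\alpha2(t-s)^2\le\tfrac\alpha2(\bar t-\bar s)^2+g_1(t)-g_2(s)-\alpha(t-\bar t)^2-\alpha(s-\bar s)^2 .$$
Consequently Theorem \ref{sums} applies at $(\bar x,\bar y)$ to $\max_t(u-g_1)$ and $\min_s(v-g_2)$, and $\bar t,\bar s$ are the only optimal times there. The optimal times at the approximating points in the definition of $\overline J^\pm$ therefore converge to $\bar t$ and $\bar s$. By \eqref{reduce},
$$\tau+G_*(p,A+\sigma I)\le-\eps/T^2,\qquad\tau+G^*(p,A-\sigma I)\ge0 .$$
For large $\alpha$ this is impossible, as in the proof of Theorem \ref{comparison}.

(2) and (3). We first check that the upper relaxed limit $u$, in space and time, of locally uniformly bounded subsolutions $u_k$ on $X_k$ is a subsolution. Let $\varphi$ and $g$ be test functions for $u$ at $(x,t)$. Add $(t'-t)^2$ to $g$, and take a small interval $\mathcal I$ about $t$. Then $\hat u$ is the upper relaxed limit of $\hat u_k$, and $\hat u-\varphi$ has a local maximum at $x$. Apply Proposition \ref{stab}. The optimal times at the resulting points $x_k$ converge to $t$, so \eqref{reduce} gives the subsolution inequality as $k\to\infty$ and $\delta\to0$.

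Next, given $\eta>0$, choose $L$ so that $|f_k(x)-f_k(y)|\le\eta+Lh_y(x)$ for all $k$ and $x,y\in X_k$. By Corollary \ref{ae}(2) and the local boundedness of $G$, the functions
$$f_k(y)\pm(\eta+Lh_y(x)+L't)$$
are supersolutions and subsolutions respectively, for some $L'$ independent of $k$ and $y$. The same construction applies to $f$ on $X$.

The proof of Theorem \ref{perron} now gives (2), with $\varphi(x)+g(t)+\eps$ in place of $\varphi+\eps$. The barriers force the correct initial value. They do the same for both relaxed limits of $S_tf_k$, so (1) implies (3).

(4) By approximation and (1), we may assume that $\theta$ is a smooth diffeomorphism of $\R$ with $\theta'>0$. Let $H=\theta^{-1}$, let $u$ be a subsolution, and let $(\tau,p,A)\in\mathcal P^+(\theta\circ u)(x,t)$. Normalize the test functions by $\varphi(x)=g(t)=0$, and put $c=\theta(u(x,t))$. Near $(x,t)$,
$$u\le H(c+\varphi+g)\le H(c)+\Bigl[H'(c)\varphi+\bigl(\tfrac12H''(c)+\delta\bigr)\varphi^2\Bigr]+\Bigl[H'(c)g+C_\delta g^2\Bigr].$$
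The first bracket is an increasing smooth function of $\varphi$ near $x$, so it is semiconcave. As $\delta$ is arbitrary,
$$\bigl(H'(c)\tau,\ H'(c)p,\ H'(c)A+H''(c)p\otimes p\bigr)\in\mathcal P^+u(x,t).$$
The hypothesis on $G$ gives $\tau+G_*(p,A)\le0$. Supersolutions are treated in the same way, and uniqueness finishes the proof.
\end{proof}

\section{Examples and applications}

The Pucci operators, every Isaacs operator that is rotation invariant and has bounded constant coefficients, and the eigenvalue operators $G=-\lambda_j(A)$ are admissible for all $K$. When $K=0$, so is every continuous rotation invariant function that is nonincreasing in $A$, for example $-\prod_j\max\{\lambda_j(A),0\}$.

\begin{ex}[Mean curvature flow]
The operator
$$G(p,A)=-\tr A+\langle Ap,p\rangle/|p|^2$$
is admissible and satisfies the hypothesis of Theorem \ref{parabolic}(4). Given a closed set $\Gamma\subset X$, choose a continuous $f\le0$ with zero set $\Gamma$, and put $\Gamma_t=\{S_tf=0\}$.

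This does not depend on $f$. Indeed, any two choices satisfy $f_1\le\theta\circ f_2$ for a continuous nondecreasing $\theta$ that is negative on $(-\infty,0)$. Then $S_tf_1\le\theta\circ S_tf_2$, which gives one inclusion, and the other follows by symmetry. Thus the level set flow of \cite{CGG,ES,Il} is defined on every $X\in\A(n,K)$, and its level set functions vary continuously with $X$.
\end{ex}

\begin{ex}[The Laplacian]
The solution of $u-\tr D^2u=f$ is the usual weak solution $(1-\Delta)^{-1}f$. To see this, let $V=-(-u)^\alpha$. Proposition \ref{magic} gives $V-\tr D^2V\ge f-o(1)$ almost everywhere, uniformly as $\alpha\to\infty$. By (A2) and the weak maximum principle, $V\ge(1-\Delta)^{-1}f-o(1)$. The opposite bound follows by using $u^\alpha$.

This equation also shows that collapse must be excluded from Theorem \ref{main}. For a smooth positive periodic $b$, the tori with metrics $ds^2+\eps^2b(s)^2d\phi^2$ have bounded curvature and converge to the same circle whatever $b$ is. For $f=f(s)$, the solution satisfies $u-u''-(b'/b)u'=f$, which depends on $b$.
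\end{ex}

We come to the lifting problem.

\begin{thm}\label{lift}
Let $X_k\to X$ in $\A(n,K)$. Let $f$ be $\lambda$-concave on an open set $\Omega\subset X$, and let $E\subset\Omega$ be compact. Then there are $\rho>0$, numbers $\lambda_k\to\lambda$ and, for large $k$, $\lambda_k$-concave functions $f_k$ on $\{x\in X_k:d(x,E)<\rho\}$ that converge uniformly to $f$. One can take $\lambda_k=\lambda$ if $\lambda\ne0$ or if $\Omega=X$.

In particular, every $\lambda$-concave function on $X$ is a uniform limit of $\lambda$-concave functions on $X_k$.
\end{thm}

\begin{proof}
Choose $\rho$ so that the closed $5\rho$-neighborhood of $E$ in $X$ lies in $\Omega$. Let $\tilde f\in C(Z)$ agree with $f$ on that neighborhood. Let $\chi:Z\to[0,1]$ be continuous, equal to $1$ within distance $3\rho$ of $E$, and equal to $0$ beyond distance $4\rho$. On $X$ and on every $X_k$ consider the equation
\begin{equation}\label{pen}
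u-\tilde f-\chi\min\bigl\{(\lambda_{\max}(D^2u)-\lambda)^+,\,1\bigr\}=0,
\end{equation}
where $\lambda_{\max}$ is the largest eigenvalue. It satisfies (H1)--(H3).

On $X$, the function $\tilde f$ is trivially a subsolution. It is also a supersolution, because by Corollary \ref{ae}(2) every subjet $(p,A)$ of $f$ has $A\le\lambda I$. The solutions $u_k$ on $X_k$ exist by Theorem \ref{perron} and are uniformly bounded. By Theorem \ref{main},
$$\eps_k:=\max_{X_k}|u_k-\tilde f|\to0.$$
Once $\eps_k<1$, equation \eqref{pen} shows that $A\le(\lambda+\eps_k)I$ for all $(p,A)\in J^-u_k(x)$ with $\chi(x)=1$.

Put $f_k=-(-u_k)^{\alpha_k}$. Since $u_k$ is uniformly continuous, we can take $\alpha_k$ so large that $|f_k-u_k|\le1/k$ and that the distance $\ell$ from any point to any of its feet satisfies $\ell<\rho$ and $K\alpha_k\ell^4\le1/k$. Then $f_k$ is semiconcave. By Proposition \ref{magic},
$$D^2f_k\le\lambda_kI,\qquad\lambda_k=\lambda+\eps_k+1/k,$$
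outside a null set $N$ in the $\rho$-neighborhood of $E$.

We check that $f_k$ is $\lambda_k$-concave there. By continuity it suffices to consider a segment $[a,b_0]$ in the interior of a geodesic in that neighborhood. This segment is the only geodesic joining its ends. For almost every $b$ there is a unique geodesic $\gamma_b:[0,1]\to X_k$ from $a$ to $b$. For each $t\in(0,1)$, the Lipschitz property in (A1) shows that $\gamma_b(t)\notin N$ for almost every $b$. By Fubini's theorem, for almost every $b$ we have $\gamma_b(t)\notin N$ for almost every $t$.

For such $b$ near $b_0$, the semiconcave function $f_k\circ\gamma_b$ has second derivative at most $\lambda_kd(a,b)^2$ almost everywhere. The same bound therefore holds in the sense of distributions. Letting $b\to b_0$ gives $\lambda_k$-concavity along $[a,b_0]$.

If $\lambda\ne0$, replace $f_k$ by $(\lambda/\lambda_k)f_k$. If $\lambda=0$ and $\Omega=X$, then $f$ is superharmonic by (A2), hence constant, and there is nothing to prove.
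\end{proof}

The last application uses three further known results.
\begin{enumerate}
\item[(i)] Near any point of an Alexandrov space there is a function that is $\lambda$-concave for some $\lambda<0$ and has a strict maximum at that point \cite{Per1,Ka02}.
\item[(ii)] The boundary of a convex body in a Riemannian manifold of sectional curvature at least $\kappa$ has curvature at least $\kappa$ in its length metric. This is Buyalo's theorem; see \cite{AKP}.
\item[(iii)] If compact Alexandrov spaces with a common lower curvature bound converge without collapse, and their boundaries converge as subsets, then the boundaries converge as length spaces \cite[Theorem 1.2]{Pe97}.
\end{enumerate}

\begin{cor}
Let $n\ge3$, and let $X$ be an $n$-dimensional Gromov--Hausdorff limit of closed Riemannian $n$-manifolds $M_k$ of sectional curvature at least $\kappa$. Let $f$ be concave on an open subset of $X$. Suppose that $\Sigma=\{f=0\}$ is compact and contains no local maximum of $f$. Then each component of $\Sigma$, with its induced length metric, is an Alexandrov space of curvature at least $\kappa$.
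\end{cor}

\begin{proof}
Let $x\in\Sigma$, and take a function $g$ as in (i) on a ball about $x$ within the domain of $f$. Add a constant to $g$ so that $g(x)>0$ and $\{g\ge0\}$ is a compact subset of a much smaller ball. For $\eps\ge0$ put
$$g_\eps=\min\{f+\eps g,\ g\},\qquad Y_\eps=\{g_\eps\ge0\}.$$
Each $g_\eps$ is concave and positive somewhere. So $Y_\eps$ is a convex body, that is, a compact convex set with nonempty interior. It is an $n$-dimensional Alexandrov space with boundary $\{g_\eps=0\}$.

For $\eps>0$ the function $g_\eps$ is $\lambda$-concave for some $\lambda<0$. By Theorem \ref{lift} it is a uniform limit of concave functions $g_{\eps,k}$ on subsets of $M_k$. For large $k$ the sets $Y_{\eps,k}=\{g_{\eps,k}\ge0\}$ are convex bodies, and by (ii) their boundaries have curvature at least $\kappa$.

Concavity and uniform convergence imply that $Y_{\eps,k}\to Y_\eps$ and $\partial Y_{\eps,k}\to\partial Y_\eps$ as subsets. By (iii), $\partial Y_\eps$ has curvature at least $\kappa$. The same argument as $\eps\to0$ shows that $\partial Y_0$ has curvature at least $\kappa$. Since $\partial Y_0$ coincides with $\Sigma$ near $x$, the globalization theorem \cite{BGP} completes the proof.
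\end{proof}

\end{document}
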